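\documentclass[12pt,oneside]{amsart}
\usepackage{amsthm,amsmath,amssymb,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{note}[thm]{Notes}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\Kb}{{\overline K}}
\newcommand{\Gb}{{\overline G}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ini}{\operatorname{in}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Subvarieties of very general abelian varieties]{The Holomorphic Euler Characteristics of Subvarieties of Very General Abelian Varieties}
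\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the holomorphic Euler characteristic $\chi(X)$ of a subvariety $X$ of a very general abelian variety of dimension $g$. Points and theta divisors have $\chi=1$. Using generic vanishing and rank one degenerations we show that every subvariety of positive dimension and of codimension $c\geq2$ has $\chi(X)\geq2^{\sqrt g/2}$ and $\chi(X)\geq2^{(c-1)/2}$. This gives a superpolynomial Castelnuovo--de Franchis inequality for varieties whose Albanese variety is very general. We also bound the number of points of $X$ in a very general finitely generated subgroup, linearly in $\chi(X)$ and independently of the rank.
\end{abstract}

\maketitle

\section*{Introduction}

Two classical questions about a projective variety are how simple its subvarieties can be and through how many prescribed points they can pass. For a subvariety $X$ of a complex abelian variety $A$, a natural measure of complexity is the Euler characteristic $\chi(X)$ of the canonical bundle of a resolution. This is the rank of the Fourier--Mukai transform of that bundle, and for a curve it is the geometric genus minus one. On a principally polarized abelian surface, Maciocia \cite{Mac} used the transform to determine the incidence of points with the curves in translates of $|\Theta|$ and $|2\Theta|$. Our aim is to take up both questions for all subvarieties of a very general abelian variety of any dimension $g$.

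Points and theta divisors have $\chi=1$. We shall find that nothing of the kind happens in the dimensions between them. If $X$ has dimension $k\geq1$ and codimension $c\geq2$ then, whatever its singularities,
\[
\chi(X)\ \geq\ \max\left\{\,2^{\sqrt g/2},\ \ 2^{(c-1)/2},\ \ \binom{g-1}{k}\right\}.
\]
Moreover, if $\Gamma\subset A$ is generated by finitely many very general points then $X$ meets each coset of $\Gamma$ in at most $3\cdot2^{-(c+1)/2}\chi(X)$ points. Here $X$ is allowed to depend on $\Gamma$. For a divisor the bound is $g\chi(X)$, and the theta divisor attains it.

The earlier lower bounds known to us are polynomial. That $\chi(X)\geq1$ follows from a theorem of Ein and Lazarsfeld \cite{EL}. The Castelnuovo--de Franchis inequality of Pareschi and Popa \cite{PP} gives $\chi(X)\geq c$ when $A$ is the Albanese variety of the resolution. For curves and $g\geq4$, Pirola \cite{Pi} proved that $\chi(X)\geq g(g-1)/2$. Engel and Schreieder \cite{ES}, building on \cite{EGFS}, have shown that in the principally polarized case the class of $X$ is a multiple of the minimal class by a factor which is exponential in $c$. This does not bound $\chi(X)$, since the image of $X$ under multiplication by a large prime is birational to $X$ and has arbitrarily large degree.

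Our tools are generic vanishing and Mumford's rank one degenerations. Such degenerations have long been used to study curves on generic Jacobians (see \cite{BP} and \cite{Mar}), and the initial degenerations and balancing conditions which we use are standard in tropical geometry (see \cite{Gu} and \cite{BPR}). We let $A$ degenerate to a cycle of $\mathbb P^1$-bundles over an abelian variety $B$ of dimension $g-1$. Then $X$ leaves behind subvarieties of $B$ whose Euler characteristics add up to at most $\chi(X)$. The cycle is closed up by a very general translation of $B$, and this tends to double the number of points which these subvarieties share with a very general subgroup. Following the points from one dimension to the next gives the bound which is exponential in $c$. Codimension two needs a different argument. There we follow divisors on which a non-torsion line bundle is trivial away from translates of a given subvariety, and we need a further piece of the weight filtration to show that this property persists.

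The plan of the paper is this. Section one introduces generic pairs $(A,\Gamma)$, and sections two and three recall what we need about generic vanishing and Mumford's construction. In sections four and five we describe the semistable models of a subvariety and prove the basic inequality. Sections six and seven deal with codimensions one and two, and section eight with the general case. Section nine contains applications to irregular varieties and to curves, and the appendix collects the bounds in a table.

For comparison, an intersection of $c$ general translates of a theta divisor has $\chi$ equal to the number of surjections from a set with $g$ elements to one with $c$ elements. In codimension two this is $2^g-2$. We do not obtain a lower bound which is exponential in $g$ when $c$ is fixed, and we do not know whether one holds.

\section{Generic pairs}

We work over $\C$, or over a field isomorphic to $\C$. Subvarieties, and in particular divisors, are closed and irreducible unless they arise as the divisor of a section. Until section nine, $A$ is principally polarized of dimension $g\geq1$, with theta bundle $L$. For $u\in A$ we write $\cP_u=\tau_u^*L\otimes L^{-1}$, where $\tau_u$ is translation by $u$.

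\begin{definition}
Let $a_1,\dots,a_r\in A$, where $r\geq0$, and let $\Gamma$ be the subgroup which they generate. We call $(A,\Gamma)$ a \emph{generic pair} if $(A;a_1,\dots,a_r)$ cannot be defined over a field of transcendence degree less than $g(g+1)/2+rg$ over $\Q$.
\end{definition}

The moduli space of such tuples is irreducible over $\Q$ and has dimension $g(g+1)/2+rg$, so a pair is generic precisely when it lies over the generic point. In particular, a very general tuple gives a generic pair, and any two generic pairs with the same $g$ and $r$ are carried into one another by an isomorphism of their ground fields. For a generic pair, $A$ is simple and $\Gamma$ is free of rank $r$. Hence
\begin{equation}\label{e:move}
X+x\neq X\qquad\text{for every subvariety $X\neq A$ and every non-zero $x\in\Gamma$.}
\end{equation}

\begin{notation}
Throughout, $X$ has dimension $k$ and codimension $c$. We put $\chi(X)=\chi(\omega_{X'})$ for a resolution $X'$ of $X$, and
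\[m(X)=\sup_{x\in A}\,|X\cap(x+\Gamma)|.\]
Both are unchanged by translations and by isomorphisms of the ground field. A point has $\chi=m=1$, while $\chi(A)=0$.
\end{notation}

\section{Generic vanishing}

In this section $B$ is a simple principally polarized abelian variety. We give elements of $\Pic^0B$ their flat unitary structures and omit pull-backs of line bundles from the notation. The following is due to Green and Lazarsfeld.

\begin{lemma}\label{l:GV}
Let $f:S\to B$ be a morphism from a smooth projective variety whose image $V$ has dimension $d$. For all but finitely many $\alpha\in\Pic^0B$:
\begin{enumerate}
\item $H^0(\Omega^j_S\otimes\alpha)=0$ for $j<d$;
\item over a dense open subset of $V$, each element of $H^0(\Omega^d_S\otimes\alpha)$ is pulled back from the Stein factorization of $f$;
\item if $\dim S=d$ then $h^0(\omega_S\otimes\alpha)=\chi(\omega_S)$.
\end{enumerate}
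\end{lemma}
\begin{proof}
The loci where $h^j(S,\alpha^{-1})$ jumps are finite unions of translates of abelian subvarieties \cite[Thm 0.1]{GL2}. As $B$ is simple, they are finite. Away from them, cup product with $H^1(\OO_B)$ vanishes on $H^j(S,\alpha^{-1})$ (see \cite[\S1]{GL1}). By conjugation, every $\eta\in H^0(\Omega^j_S\otimes\alpha)$ then satisfies $\eta\wedge f^*\theta=0$ for all holomorphic $1$-forms $\theta$ on $B$. At a general point these forms span a space of dimension $d$. So $\eta=0$ if $j<d$. If $j=d$ then, locally over the smooth locus of $S\to V$, the form $\eta$ is a holomorphic function times the pull-back of a generator of $\omega_V\otimes\alpha$, and the function is constant on the connected components of the fibres. Part (3) follows from (1) by conjugation and Serre duality.
\end{proof}

In particular, $\chi(V)\geq0$. If a variety of maximal Albanese dimension has $\chi=0$ then its Albanese image is fibred by translates of a non-zero abelian subvariety \cite[Thm 3]{EL}. Since $B$ is simple, it follows that
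\begin{equation}\label{e:pos}
\chi(V)\geq1\qquad\text{for every subvariety }V\neq B.
\end{equation}

\begin{lemma}\label{l:div}
Let $S$ be a normal projective variety of dimension $d\geq1$ and let $f:S\to B$ be generically finite onto its image. Let $s$ be a non-zero rational section of $\cP_u$ over $S$, where $u$ is not torsion. Then the cycle $f_*\dv(s)$ has both a positive and a negative coefficient.
\end{lemma}
\begin{proof}
The cycle has degree zero, so it suffices to show that it is not zero. The preimages of $d-1$ general very ample divisors of $B$ cut out a smooth irreducible curve $C\subset S$. If $f_*\dv(s)=0$ then $f_*\dv(s|_C)=0$, and so $\cP_u$ is in the kernel of $\Pic^0B\to\Pic^0C\to B$. But $f(C)$ generates $B$, so this composite is, up to sign, a polarization of $\Pic^0B$. Its kernel is therefore finite.
\end{proof}

\section{Mumford's degeneration}

Let $g\geq2$ and let $(B,\Z b)$ be a generic pair of dimension $g-1$ over $\C$ with one generator $b$. Let $k_1\subset\C$ be the algebraic closure of its field of moduli. This has transcendence degree $g(g+1)/2-1$. The point $b$ determines an extension
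\[1\longrightarrow\mathbb G_m\longrightarrow G\stackrel{\pi}{\longrightarrow}B\longrightarrow0,\]
which we write multiplicatively. The fibre coordinate $z$ is a nowhere vanishing section of $\cP_{\pm b}$ over $G$. The sign depends on conventions and plays no role. Adding the sections $z=0$ and $z=\infty$ gives a $\mathbb P^1$-bundle $\Gb\to B$ on which $G$ acts.

Put $K=\C((t))$, $K_e=\C((t^{1/e}))$, $R_e=\C[[t^{1/e}]]$ and $\Kb=\bigcup K_e$. Every $x\in G(\Kb)$ is uniquely the product of a power $t^{h(x)}\in\mathbb G_m(\Kb)$ and an integral point. We call $h(x)\in\Q$ the \emph{height} of $x$, write $\ini(x)\in G(\C)$ for the reduction of the integral point, and put $\rho(x)=\pi(\ini(x))$. The maps $h$, $\ini$ and $\rho$ are homomorphisms.

Choose $q_0\in G(k_1)$ over $b$ and an integer $N\geq3$, and let $q=t^Nq_0$. We use the following facts about Mumford's construction (see \cite{Mum}, \cite[Ch.~III]{FC}, \cite{BL} and \cite{Ku}).
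\begin{itemize}
\item[(M1)] The rigid analytic quotient $G_K/q^{\Z}$ is a principally polarized abelian variety $A$ over $K$, with semiabelian reduction $G$. We have $A(\Kb)=G(\Kb)/q^\Z$, and a theta bundle of $A$ and a theta bundle of $B$ have the same pull-back to $G_K$.
\item[(M2)] For each $e$, $A$ has a regular projective model $\cA_e$ over $R_e$. Its formal completion is the quotient, by a free action of $\Z$, of a formal scheme $\tilde\cA_e$ which maps to $B$. The special fibre of $\tilde\cA_e$ is a reduced chain of copies $\Gb_\lambda$ of $\Gb$, indexed by $\lambda\in\frac1e\Z$. The generator of $\Z$ takes $\Gb_\lambda$ to $\Gb_{\lambda+N}$ and covers $\tau_b$. A point $x$ of height $\lambda\in\frac1e\Z$ specializes to $\ini(x)\in G\subset\Gb_\lambda$.
\end{itemize}

Now let $n_1,\dots,n_r$ be any integers and let $(y_1,\dots,y_r)\in G^r(\C)$ be a generic point over $k_1$. Let $\tilde\Gamma\subset G(K)$ be generated by $q$ and the points $t^{n_i}y_i$, and let $\Gamma\subset A(K)$ be generated by the images $a_i$ of the latter. Then $\rho$ maps $\tilde\Gamma$ isomorphically onto the group $\Gamma'$ generated by $b$ and the $\pi(y_i)$. Observe that $(B,\Gamma')$ is a generic pair and that $\Gamma\cong\Gamma'/\Z b$.

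\begin{prop}
The pair $(A,\Gamma)$ is generic over $\Kb$.
\end{prop}
\begin{proof}
Let $K_0\subset\Kb$ be a finitely generated field over which $A$ and the $a_i$ are defined, with the induced valuation. After a finite extension, $A$ has semiabelian reduction over $K_0$. This reduction commutes with base change. So $G$ is defined over the algebraic closure $k_0\subset\C$ of the residue field of $K_0$, and the valuation of $K_0$ is not trivial. As $G$ determines $(B,\pm b)$, we have $k_1\subset k_0$. The points $Na_i$ reduce to $y_i^Nq_0^{-n_i}$, so these lie in $G(k_0)$. Together they form a generic point of $G^r$ over $k_1$. Hence $k_0$ has transcendence degree at least $g(g+1)/2-1+rg$. That of $K_0$ is strictly larger because the valuation is not trivial.
\end{proof}

So any generic pair of dimension $g\geq2$ may be identified, through an isomorphism $\C\cong\Kb$, with one of this form. We call such an identification a \emph{degeneration}. Given a finite set $\Sigma\subset\Gamma$, we can choose the $n_i$ and $N$ so that the elements of $\Sigma$ have distinct heights modulo $N$. We then say that the degeneration \emph{separates} $\Sigma$. We write $\tilde x\in\tilde\Gamma$ for a lift of $x\in\Gamma$.

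\section{Models and their labels}

Fix a degeneration and a subvariety $X\neq A$ over $\Kb$ of dimension $k\geq1$.

\begin{definition}
Let $e$ be such that $X$ has a point over $K_e$. A \emph{model} of $X$ of level $e$ is a regular scheme $\cZ$, flat and projective over $R_{e'}$ for some multiple $e'$ of $e$, together with a morphism $\cZ\to\cA_e\otimes R_{e'}$. We require that the generic fibre be a resolution of $X$ and that the special fibre $Z$ be reduced with simple normal crossings.
\end{definition}

Models of any such level exist by semistable reduction. We can also arrange that the preimage of a given proper closed subset of $X$ has pure codimension one and that its closure, together with $Z$, has simple normal crossings (see \cite{KKMS} and \cite[Thm 7.17]{KM}).

Let $\tilde\cZ$ be the formal scheme obtained by pulling back the covering in (M2), and let the $Z_i$ be the components of its special fibre $\tilde Z$. A \emph{$p$-stratum} is a connected component of an intersection of $p+1$ of the $Z_i$. It is smooth and projective of dimension $k-p$, and maps isomorphically to a stratum of $Z$. Its \emph{label} is its image in $B$. The group $\Z$ acts freely on the strata with finitely many orbits, and its generator translates labels by $b$. By \eqref{e:move}, only finitely many strata have a given label $V\neq B$.

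The section $z$ has neither zeros nor poles on the generic fibre of $\tilde\cZ$. Write its divisor as $e'\sum h_iZ_i$ and call $h_i$ the \emph{height} of $Z_i$. Then $t^{-h_i}z$ restricts to a rational section $z_i$ of $\cP_{\pm b}$ over $Z_i$, with
\begin{equation}\label{e:zi}
\dv(z_i)=e'\sum_{j\neq i}(h_j-h_i)\,Z_j\cap Z_i .
\end{equation}
This section defines a rational map $\phi_i:Z_i\dashrightarrow G$. We denote the closure of its image in $\Gb$ by $\Phi_i$.

\begin{definition}
A component $Z_i$ is \emph{horizontal} if its label has dimension $k$. An \emph{edge} is a $1$-stratum $E\subset Z_i\cap Z_j$, with $h_i<h_j$, whose label has dimension $k-1$. We say that $E$ \emph{leaves} $Z_i$ and \emph{enters} $Z_j$.
\end{definition}

For $\lambda\in\Q$, let $X(\lambda)\subset G(\C)$ be the set of the $\ini(x)$, where $x\in G(\Kb)$ has height $\lambda$ and lies over $X$.

\begin{lemma}\label{l:initial}
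\begin{enumerate}
\item $X(h_i)$ contains a dense subset of $\Phi_i$.
\item If $\lambda\in\frac1e\Z$ then $X(\lambda)$ is contained in the union of the $\Phi_i$ of dimension $k$ with $h_i=\lambda$. Each such $Z_i$ is horizontal or has the same label as some edge.
\item If $\lambda$ is not one of the $h_i$ then $\pi(X(\lambda))$ is contained in the union of the labels of the finitely many $1$-strata in intersections $Z_i\cap Z_j$ with $h_i<\lambda<h_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is Hensel's lemma. For (2), the closure of $X$ in $\cA_e\otimes R_{e'}$ is the image of $\cZ$ and its special fibre has pure dimension $k$. By (M2), a point of $X(\lambda)$ lies on a component of the preimage of this fibre which meets $G\subset\Gb_\lambda$. That component is the image of some $Z_i$. Then $h_i=\lambda$ and the component is $\Phi_i$. If $Z_i$ is not horizontal then its label has dimension $k-1$ and $z_i$ is not constant on the general fibre over the label. So $z_i$ has a zero there, and \eqref{e:zi} gives an edge with the same label.

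For (3), lift a point of $X$ to the resolution and let it specialize in $\tilde Z$. Choose local equations $w_i$ for the components through the limit so that $\prod w_i=t^{1/e'}$. Then $z$ is a unit times $\prod w_i^{e'h_i}$, and so the height of the point is a convex combination of these $h_i$.
\end{proof}

\begin{lemma}\label{l:path}
\begin{enumerate}
\item Every edge, with label $W$ say, belongs to a path of edges with label $W$ along which the heights increase, whose two end components are horizontal and whose other components have label $W$.
\item There is a horizontal component.
\item For each horizontal component there is an edge which leaves it and an edge with a different label which enters it.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that an edge with label $W$ lies on a component $Z_i$ which is not horizontal. Then $Z_i$ has label $W$, and \eqref{e:zi} has degree zero on the general fibre of $Z_i\to W$. So there are edges with label $W$ both entering and leaving $Z_i$. We can therefore prolong the path in each direction until we meet a horizontal component. This must happen because only finitely many strata have label $W$. Part (2) follows from (1) and Lemma \ref{l:initial}(2), since $X$ has a point over $K_e$. Part (3) is Lemma \ref{l:div} applied to $z_i$.
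\end{proof}

\begin{notation}
Choose one horizontal component from each $\Z$-orbit and let $Y_1,\dots,Y_n$ be their labels. For each chosen component, list the distinct labels of the edges which leave it. Putting these $n$ lists together, we get a list $W_1,\dots,W_l$, possibly with repetitions. We call its members the \emph{children} of $X$. They have codimension $c$ in $B$. By Lemma \ref{l:path}, $l\geq n\geq1$ and the label of any edge is a translate of a child by an element of $\Z b$.
\end{notation}

\section{The basic inequality}

The $p$-strata are the $p$-simplices of the dual complex of $\tilde Z$. For a subvariety $V\neq B$, let $C_j(V)$ be the space of rational $j$-chains supported on strata whose label is exactly $V$. Define $\partial:C_j(V)\to C_{j-1}(V)$ by taking the usual boundary and discarding the strata with a larger label.

\begin{definition}
If $\dim V=k-p$, with $p\geq0$, then $H(V)$ is the kernel of $\partial$ on $C_p(V)$.
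\end{definition}

\begin{prop}\label{p:basic}
We have $\chi(X)\geq\sum_V\chi(V)\dim H(V)$, where $V$ runs through representatives of the proper subvarieties of $B$ of dimension at most $k$, modulo translation by $\Z b$.
\end{prop}
\begin{proof}
Let $\alpha\in\Pic^0B$ have prime order $\ell$ and regard it as a $\mu_\ell$-torsor. Since $\tau_b^*\alpha\cong\alpha$, its pull-back to the chain in (M2) descends to the special fibre of $\cA_e$. It then extends to $\cA_e$ by \cite[X, Th\'eor\`eme 2.1]{SGA}. Let $\alpha'$ be the resulting line bundle. It has no sections on the special fibre and hence none on $A$. So it has order exactly $\ell$ in $\Pic^0A$. Take $\ell$ so large that Lemma \ref{l:GV} applies to $\alpha'$ on the generic fibre of $\cZ$ and to $\alpha$ on every stratum.

The \'etale cover of $\cZ$ defined by $\alpha'$ has a reduced special fibre with normal crossings. So $h^k(\OO)$ is the same on its two fibres \cite{DJ}. By semicontinuity, the same is true for each power of $\alpha'$ on the fibres of $\cZ$. Hence
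\[\chi(X)=h^k(Z,{\alpha'}^{-1}).\]
Resolve ${\alpha'}^{-1}|_Z$ by its restrictions to the strata of $Z$, and resolve each of these by its Dolbeault complex. The antiholomorphic forms are killed by $\bar\partial$, are preserved by restriction, and map isomorphically onto the cohomology of each stratum. So they form a quasi-isomorphic subcomplex. After conjugation, we see that $\chi(X)$ is the sum over $p$ of the dimensions of the cokernels of the alternating restriction maps
\[\delta_p:\bigoplus_S H^0(\Omega_S^{k-p}\otimes\alpha')\longrightarrow\bigoplus_T H^0(\omega_T\otimes\alpha').\]
Here $S$ and $T$ run through the $(p-1)$-strata and the $p$-strata of $Z$, and the source is zero for $p=0$. We lift all such forms to $\tilde Z$, where $\alpha'$ becomes $\alpha$.

Let $V$ have dimension $k-p$ and let $V'$ be a resolution. A $p$-stratum $T$ with label $V$ is generically finite over $V$. Let
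\[\operatorname{av}_T:H^0(\omega_T\otimes\alpha)\longrightarrow H^0(\omega_{V'}\otimes\alpha)\]
be the trace divided by the degree. It is surjective and its target has dimension $\chi(V)$. For $\sigma=\sum\sigma_TT\in H(V)$, put $\Lambda_\sigma(\eta)=\sum\sigma_T\operatorname{av}_T(\eta_T)$.

We claim that $\Lambda_\sigma\circ\delta_p=0$. Let $S$ be a $(p-1)$-stratum which contains some $T$ with label $V$, and let $\eta_S\in H^0(\Omega^{k-p}_S\otimes\alpha)$. If the label of $S$ is larger than $V$ then $\eta_S=0$ by Lemma \ref{l:GV}(1). If it equals $V$ then Lemma \ref{l:GV}(2) shows that $\operatorname{av}_T(\eta_S|_T)$ is the average of $\eta_S$ over the sheets of the Stein factorization of $S\to V$. This does not depend on $T\subset S$, and so the contribution of $\eta_S$ vanishes because $\partial\sigma=0$. This proves the claim.

By \eqref{e:move}, distinct $p$-strata whose labels are among our representatives have distinct images in $Z$. So the forms $\operatorname{av}_T(\eta_T)$ can be prescribed independently. Letting $\sigma$ run through a basis of each $H(V)$, we obtain a surjection from the cokernel of $\delta_p$ to a space of dimension $\sum_{\dim V=k-p}\chi(V)\dim H(V)$.
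\end{proof}

\begin{cor}\label{c:basic}
We have $\chi(X)\geq\sum_{i=1}^n\chi(Y_i)+\sum_{j=1}^l\chi(W_j)$.
\end{cor}
\begin{proof}
If $V\neq B$ has dimension $k$ then $\dim H(V)$ is the number of horizontal components with label $V$. As $\chi(B)=0$, this accounts for the first sum. Now let $V$ have dimension $k-1$. For each horizontal component which is left by an edge with label $V$, choose a path as in Lemma \ref{l:path}(1) starting there. The number of these paths is the number of children which are translates of $V$ by $\Z b$, and each path lies in $H(V)$. They are linearly independent: in a non-trivial combination, a starting component of least height has a non-zero coefficient in the usual boundary.
\end{proof}

\section{$c=1$}

We begin with a count which is valid in every codimension. For subvarieties of $B$, the number $m$ is taken with respect to $\Gamma'$.

\begin{lemma}\label{l:points}
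Suppose that $k\geq1$ and $c\geq1$, and let $M\leq m(X)$ be a positive integer. After translating $X$, there is a degeneration such that every model satisfies
\[\sum_{i=1}^n m(Y_i)\geq2M-n\qquad\text{and}\qquad\sum_{j=1}^l m(W_j)\geq M-n.\]
Moreover, if $n=1$ then $m(Y_1)\geq2$.
\end{lemma}
\begin{proof}
We may assume that $X$ contains a set $\Sigma\subset\Gamma$ of $M$ points. Take a degeneration which separates $\Sigma$, and let $x\in\Sigma$. By Lemma \ref{l:initial}(2), $\rho(\tilde x)$ lies on the label of a horizontal component of height $h(\tilde x)$ or on the label of an edge. The heights are distinct modulo $N$, so the first alternative holds for at most $n$ points. For each of the other points, $\rho(\tilde x)$ lies on a translate of a child by $\Z b$ and, by Lemma \ref{l:path}(1), on the labels of two distinct horizontal components.

Move each of these horizontal components to the chosen member of its orbit. We obtain pairs $(i,y)$ with $y\in Y_i$ and $y\in\rho(\tilde x)+\Z b$. Two distinct components give distinct pairs, since if they are in the same orbit they are moved by different multiples of $b$. Distinct points $x$ give distinct cosets of $\Z b$ in $\Gamma'$. The two inequalities follow.

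If $n=1$ then the two ends of a path are in the same orbit. So $Y_1$ meets $Y_1+jb$ for some $j\neq0$, and $m(Y_1)\geq2$.
\end{proof}

\begin{thm}\label{t:c1}
If $X$ is a divisor then $m(X)\leq g\,\chi(X)$.
\end{thm}
\begin{proof}
This is clear for $g=1$. Otherwise, let $M\leq m(X)$ and apply Lemma \ref{l:points}. The children are divisors in $B$, and $n\leq l\leq\sum\chi(W_j)$ by \eqref{e:pos}. By induction and Corollary \ref{c:basic},
\[M\leq n+(g-1)\sum\chi(W_j)\leq g\sum\chi(W_j)\leq g\,\chi(X).\qedhere\]
\end{proof}

Any $g$ points lie on a translate of the theta divisor, so this is sharp when $r\geq g-1$.

\section{$c=2$}

\begin{prop}\label{p:c2}
If $c=2$ then $\chi(X)\geq g-1$ and $\chi(X)\geq m(X)$.
\end{prop}
\begin{proof}
If $g=2$ then $X$ is a point. Otherwise the $Y_i$ are divisors in $B$, so Corollary \ref{c:basic} and \eqref{e:pos} give $\chi(X)\geq n+\sum\chi(W_j)$. Both claims follow by induction, the second with the help of Lemma \ref{l:points}.
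\end{proof}

For $g\geq2$, let $F(g)$ be the least value of $\chi$ on subvarieties of codimension two in a generic $A$ of dimension $g$. We have $F(2)=1$, and $F$ is increasing by Corollary \ref{c:basic}. A subvariety with two children has $\chi\geq2F(g-1)$. The work lies in showing that $\chi$ is also large when there is a long run of degenerations with only one child at each step.

\begin{definition}
Let $W\subset A$ have codimension two. A divisor $Y$ is \emph{tied to $W$ by} a finite set $\Sigma\subset\Gamma$ if $W+x\subset Y$ for all $x\in\Sigma$ and, for some non-zero $u\in\Gamma$, the bundle $\cP_u$ is trivial on the normalization of $Y\setminus\bigcup_{x\in\Sigma}(W+x)$.
\end{definition}

By Lemma \ref{l:div} we then have $|\Sigma|\geq2$. Note that $\Sigma$ may be enlarged by any $x\in\Gamma$ with $W+x\subset Y$.

In the next three lemmas we assume that $g\geq3$, and we fix a degeneration and a model of $W$ for which \emph{$W$ has only one child $W'$}. So all the edges of this model have labels of the form $W'+jb$. We also fix a horizontal component $U$ of this model. Its label $D$ is a divisor in $B$.

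\begin{lemma}\label{l:start}
The divisor $D$ is tied to $W'$ by a subset of $\Z b$.
\end{lemma}
\begin{proof}
Take the norm of the section \eqref{e:zi} from $U$ to the normalization of $D$. This is a rational section of a non-zero power of $\cP_b$. Its divisor is the push-forward of \eqref{e:zi}, and so is supported over the labels of edges on $U$.
\end{proof}

Now let $Y$ be tied to $W$ by $\Sigma$ and suppose that the degeneration separates $\Sigma$. Choose a model $\cZ$ of $Y$ whose level $e$ is such that the height of $U$ lies in $\frac1e\Z$. We also require that the closure of the preimage of $\bigcup(W+x)$, together with $Z$, have simple normal crossings. In the next two lemmas the symbols $Z_i$, $h_i$ and $\Phi_i$ refer to this model. The children $Y'_1,\dots,Y'_l$ of $Y$ are divisors in $B$.

\begin{lemma}\label{l:persist}
If $\chi(Y)<F(g-1)$ then every child of $Y$ is tied to $W'$.
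\end{lemma}
\begin{proof}
The trivialization of $\cP_u$ gives a rational section $s$ over the generic fibre of $\cZ$, whose divisor is supported over $\bigcup(W+x)$. Let $\Delta$ be the closure of this divisor, pulled back to $\tilde\cZ$. By (M1), the pull-back of $\cP_u$ to $G_K$ is that of $\cP_{u'}$, where $u'=\rho(\tilde u)$. So we may regard $s$ as a meromorphic section of $\cP_{u'}$ over $\tilde\cZ$. Write
\[\dv(s)=\Delta+\sum\mu_iZ_i\qquad\text{and}\qquad\dv(z)=\sum\nu_iZ_i,\]
so that $\nu_i=e'h_i$, and put
\[d(i,j,a)=(\nu_j-\nu_i)(\mu_a-\mu_i)-(\mu_j-\mu_i)(\nu_a-\nu_i).\]
This is alternating in its three arguments. Let $E\subset Z_i\cap Z_j$ be any $1$-stratum. The section $s^{\nu_j-\nu_i}z^{\mu_i-\mu_j}$ has the same order along $Z_i$ and $Z_j$. After division by a power of $t^{1/e'}$ it restricts to a rational section $s_E$ over $E$, with
\begin{equation}\label{e:sE}
\dv(s_E)=(\nu_j-\nu_i)\,\Delta|_E+\sum_{a\neq i,j}d(i,j,a)\,Z_a\cap E .
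\end{equation}
It is a section of $\cP_{u_E}$ for some $u_E\in(\nu_j-\nu_i)u'+\Z b$. Since $u\neq0$, we have $u_E\neq0$ whenever $h_i\neq h_j$.

Let $V\subset B$ be a subvariety of codimension two which is not a translate of $W'$ by an element of $\Gamma'$. We show in two steps that no component of \eqref{e:sE} has image $V$.

\smallskip\noindent\textbf{(1) The first term.}\ \ Suppose that $h_i<h_j$ and that a component of $\Delta\cap E$ has image $V$. It lies on a component of $\Delta$ whose generic fibre maps into $W+x$ for some $x\in\Sigma$. Choose a rational $\lambda$ with $h_i<\lambda<h_j$ such that $\lambda-h(\tilde x)$ is not a height in the model of $W$. At a general point of our component of $\Delta\cap E$ there are local coordinates with $w_iw_j=t^{1/e'}$ in which $\Delta$ is supported on a third coordinate hyperplane. Setting $w_i$ and $w_j$ equal to suitable positive powers of $t$, we lift this point to a point of height $\lambda$ over $W+x$. Hence $V-\rho(\tilde x)$ is contained in the closure of $\pi\bigl(W(\lambda-h(\tilde x))\bigr)$. By Lemma \ref{l:initial}(3), it is contained in the label of a $1$-stratum of the model of $W$ which joins components of different heights. That stratum has dimension $g-3=\dim V$, so it is an edge with label $V-\rho(\tilde x)$. This contradicts the choice of $V$.

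\smallskip\noindent\textbf{(2) The second term.}\ \ Note that $\dim V=\dim Y-2$. Consider the chain
\[\sigma=\sum_T d(i,j,a)\deg(T\to V)\,T\ \in\ C_2(V),\]
where $T\subset Z_i\cap Z_j\cap Z_a$ runs through the $2$-strata with label $V$, oriented by $(i,j,a)$. Let $E$ be a $1$-stratum with label $V$. The general fibre of $E\to V$ is a curve on which \eqref{e:sE} has degree zero. By step (1), the first term contributes nothing to this degree. The second contributes the coefficient of $E$ in $\partial\sigma$. Hence $\sigma\in H(V)$. If $\sigma\neq0$ then Proposition \ref{p:basic} gives $\chi(Y)\geq\chi(V)\geq F(g-1)$, contrary to our assumption. So $d(i,j,a)=0$ for every $T$ with label $V$.

\smallskip
Now let $E$ be an edge. The norm of $s_E$ to the normalization of the label of $E$ is a rational section of a non-zero power of $\cP_{u_E}$. We have just shown that its divisor is supported over translates of $W'$ by elements of $\Gamma'$. So the label is tied to $W'$.
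\end{proof}

\begin{lemma}\label{l:growth}
Suppose that $\chi(Y)<F(g-1)$. Then $l\geq\frac12|\Sigma|$, and the children $Y'_j$ are tied to $W'$ by sets $\Sigma_j\subset\Gamma'$ with $\sum_j|\Sigma_j|\geq\frac43|\Sigma|$.
\end{lemma}
\begin{proof}
Let $\lambda$ be the height of $U$ and let $\Phi\subset\Gb$ be the closure of its image. For $x\in\Sigma$ we have $\ini(\tilde x)\,W(\lambda)\subset Y(\lambda+h(\tilde x))$. By parts (1) and (2) of Lemma \ref{l:initial}, there is an $i$ with
\[\ini(\tilde x)\,\Phi\subset\Phi_i,\qquad h_i=\lambda+h(\tilde x)\qquad\text{and}\qquad\dim\Phi_i=g-1.\]
Choose one such $i$ for each $x$. There are two cases.

\smallskip\noindent\textbf{(1) $Z_i$ is not horizontal.}\ \ Its label is then the label of an edge. This is a divisor which contains $D+\rho(\tilde x)$ and so equals it. By Lemma \ref{l:start}, the corresponding child contains $W'+y$ for two different $y\in\rho(\tilde x)+\Z b$. By \eqref{e:move}, distinct points $x$ of this type give distinct children.

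\smallskip\noindent\textbf{(2) $Z_i$ is horizontal.}\ \ Identify the section $z=0$ of $\Gb$ with $B$. Some edge leaves $U$, so $\Phi\cap\{z=0\}$ contains a translate of $W'$ by an element of $\Z b$. Hence $\Phi_i\cap\{z=0\}$ contains $W'+y$ for some $y\in\rho(\tilde x)+\Z b$. This intersection has pure dimension $g-2$. As $h_i\in\frac1e\Z$, the map $Z_i\to\Phi_i$ is a surjective morphism. So each component of the intersection is the image of a component of the zero locus of $z_i$, that is, the label of an edge leaving $Z_i$. Thus one of the children listed for the orbit of $Z_i$ contains $W'+y$ for some $y\in\rho(\tilde x)+\Z b$. Since the degeneration separates $\Sigma$, distinct points $x$ of this type give distinct orbits, and so distinct members of the list.

\smallskip
Let $M_1$ and $M_2$ be the numbers of points of the two types. Then $l\geq\max\{M_1,M_2\}\geq\frac12|\Sigma|$. By Lemma \ref{l:persist}, each child is tied to $W'$ by a set with at least two elements. Enlarge these sets by the elements $y$ found above. Distinct points $x$ give distinct cosets of $\Z b$, so
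\[\sum_j|\Sigma_j|\geq\max\{2M_1+M_2,\ 2M_2\}\geq\tfrac23(2M_1+M_2)+\tfrac13(2M_2)=\tfrac43|\Sigma|.\qedhere\]
\end{proof}

\begin{prop}\label{p:recursion}
If $2\leq w\leq g-2$ then $F(g)\geq\min\bigl\{2F(g-w),\ (4/3)^{w-2}\bigr\}$.
\end{prop}
\begin{proof}
Let $X$ have codimension two and suppose that $\chi(X)<2F(g-w)$. For $j=1,\dots,w$ we construct a generic pair of dimension $g-j$, a subvariety $X_j$ of codimension two in it, and a list $\mathcal Y_j$ of divisors. Each $Y\in\mathcal Y_j$ will be tied to $X_j$ by a set $\Sigma_Y$, and
\begin{equation}\label{e:induct}
\chi(X_j)+\sum_{Y\in\mathcal Y_j}\chi(Y)\leq\chi(X),\qquad\sum_{Y\in\mathcal Y_j}|\Sigma_Y|\geq2\,(4/3)^{j-1}.
\end{equation}

Take any degeneration and any model of $X$. Since $\chi(X)<2F(g-1)$, there is only one child $X_1$. Let $\mathcal Y_1$ consist of the divisor $D$ of Lemma \ref{l:start}. Then \eqref{e:induct} holds by Corollary \ref{c:basic}.

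Suppose that we have reached stage $j<w$. Take a degeneration which separates the union of the $\Sigma_Y$, and a model of $X_j$. Since $\chi(X_j)<2F(g-w)\leq2F(g-j-1)$, there is again only one child $X_{j+1}$. Each $Y\in\mathcal Y_j$ satisfies
\[\chi(Y)\leq\chi(X)-\chi(X_j)<2F(g-w)-F(g-j)\leq F(g-j-1).\]
So Lemma \ref{l:growth} applies to each of them. Let $\mathcal Y_{j+1}$ be the list of all their children. Then \eqref{e:induct} holds for $j+1$ by that lemma and Corollary \ref{c:basic}.

Lemma \ref{l:growth} also shows that $\mathcal Y_{j+1}$ has at least $(4/3)^{j-1}$ members. Taking $j=w-1$ and using \eqref{e:pos} and \eqref{e:induct}, we find that $\chi(X)\geq(4/3)^{w-2}$.
\end{proof}

\begin{thm}\label{t:c2}
If $g\geq3$ and $c=2$ then $\chi(X)\geq2^{\sqrt g/2}$.
\end{thm}
\begin{proof}
Put $y=\sqrt g$. The function $\log_2(y^2-1)-y/2$ is concave and is positive at $y=\sqrt3$ and $y=10$. So for $g\leq100$ the theorem follows from Proposition \ref{p:c2}. For $g>100$, take $w=\lceil3y/2\rceil$. Repeated use of Proposition \ref{p:recursion} gives
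\[\log_2F(g)\geq\min\Bigl\{\Bigl\lfloor\frac{g-2}{w}\Bigr\rfloor,\ (w-2)\log_2\tfrac43\Bigr\}
\geq\min\Bigl\{\frac{y^2-2}{\frac32y+1}-1,\ \tfrac25\bigl(\tfrac32y-2\bigr)\Bigr\}.\]
Both terms are at least $y/2$ when $y\geq10$.
\end{proof}

\section{General $X$}

In higher codimension we follow the horizontal components. At each step either there are several of them or the number of points nearly doubles. To weigh these two outcomes against each other, put
\[\psi(1)=1,\qquad\psi(2)=\sqrt2\qquad\text{and}\qquad\psi(M)=\tfrac23M\quad\text{for }M\geq3.\]
This function is increasing. For all $M\geq1$ it satisfies $\psi(M)\geq\frac23M$ and $\psi(M)\geq\frac{\sqrt2}3(M+1)$.

\begin{prop}\label{p:psi}
If $k\geq1$ and $c\geq2$ then $m(X)$ is finite and $\chi(X)\geq2^{(c-1)/2}\psi(m(X))$.
\end{prop}
\begin{proof}
Let $M\leq m(X)$ be a positive integer. We show that $\chi(X)\geq2^{(c-1)/2}\psi(M)$ by induction on $c$. If $c=2$ then Proposition \ref{p:c2} gives $\chi(X)\geq\max\{2,M\}\geq\sqrt2\,\psi(M)$.

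If $c\geq3$, apply Lemma \ref{l:points} and put $M_i=m(Y_i)$. The $Y_i$ have dimension $k$ and codimension $c-1$. By induction and Corollary \ref{c:basic}, it suffices to show that $\sum\psi(M_i)\geq\sqrt2\,\psi(M)$. If $M\geq3$ then
\[\sum\psi(M_i)\geq\tfrac{\sqrt2}3\sum(M_i+1)\geq\tfrac{\sqrt2}3\cdot2M=\sqrt2\,\psi(M).\]
If $M\leq2$ and $n\geq2$ then $\sum\psi(M_i)\geq2\geq\sqrt2\,\psi(M)$. If $M\leq2$ and $n=1$ then $M_1\geq M+1$, and $\psi(M+1)=\sqrt2\,\psi(M)$.
\end{proof}

\begin{thm}\label{t:main}
Let $(A,\Gamma)$ be a generic pair of dimension $g$. Let $X\subset A$ be a subvariety of dimension $k\geq1$ and codimension $c\geq2$. Then
\begin{equation}\label{e:main}
\chi(X)\geq\max\left\{2^{\sqrt g/2},\ 2^{(c-1)/2},\ \binom{g-1}k\right\},
\end{equation}
and $X$ meets each coset of $\Gamma$ in at most $3\cdot2^{-(c+1)/2}\chi(X)$ points.
\end{thm}
\begin{proof}
The second bound in \eqref{e:main} and the last assertion follow from Proposition \ref{p:psi}. For the other two bounds we induct on $g$, using $\chi(X)\geq\chi(Y_1)+\chi(W_1)$. The binomial bound also holds for points and divisors, by \eqref{e:pos}. So it follows in general from $\binom{g-2}{k}+\binom{g-2}{k-1}=\binom{g-1}k$.

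The first bound is Theorem \ref{t:c2} if $c=2$. If $k=1$ and $g\geq4$ then it follows from the second, since $c-1=g-2\geq\sqrt g$. In the remaining cases $k\geq2$ and $c\geq3$. Then both $Y_1$ and $W_1$ satisfy the hypotheses in $B$, and $\chi(X)\geq2\cdot2^{\sqrt{g-1}/2}\geq2^{\sqrt g/2}$.
\end{proof}

\begin{note}\leavevmode
\begin{itemize}
\item[(1)] It is not enough to assume that $A$ is simple, or even that its Mumford--Tate group is as large as possible. In the Jacobian of a curve of genus $g$, the image of the $k$th symmetric power has $\chi=\binom{g-1}k$. For $k=1$ and $k=g-2$ this is only $g-1$.
\item[(2)] Even if one only wants \eqref{e:main}, the group $\Gamma$ cannot be left out of the proof. Each degeneration adds the generator $b$ to it, and the later degenerations must be free to give these generators whatever heights we please.
\end{itemize}
\end{note}

\section{Applications}

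We can now remove the restriction on the polarization and deduce an inequality of Castelnuovo--de Franchis type.

\begin{thm}\label{t:maps}
Let $A$ be a very general abelian variety of dimension $g$ with a polarization of any given type. Let $S$ be a smooth projective variety with a morphism to $A$ whose image has dimension $k\geq1$ and codimension $c\geq2$. Then $h^0(\Omega^k_S)$ is at least the right hand side of \eqref{e:main}. If $\dim S=k$ then so is $\chi(\omega_S)$.
\end{thm}
\begin{proof}
Compose the morphism with an isogeny from $A$ to a principally polarized abelian variety. Isogenous complex abelian varieties are defined over the same algebraically closed subfields, so the target is generic. Let $X$ be the image of $S$ and let $X'$ be a resolution. After blowing up $S$, we may assume that it maps onto $X'$. Pull-back then embeds $H^0(\omega_{X'}\otimes\alpha)$ in $H^0(\Omega^k_S\otimes\alpha)$. By Lemma \ref{l:GV}(3), the first space has dimension $\chi(X)$ for general $\alpha$. By semicontinuity, its dimension is at least $\chi(X)$ for trivial $\alpha$. If $\dim S=k$ then the second space has dimension $\chi(\omega_S)$ for general $\alpha$. Now apply Theorem \ref{t:main}.
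\end{proof}

\begin{cor}
Let $S$ be a smooth projective variety of positive dimension and of maximal Albanese dimension, with irregularity $q(S)\geq\dim S+2$. If its Albanese variety is very general then
\[\chi(\omega_S)\geq\max\bigl\{2^{\sqrt{q(S)}/2},\ 2^{(q(S)-\dim S-1)/2}\bigr\}.\]
\end{cor}

For a surface this reads $\chi(\OO_S)\geq2^{(q(S)-3)/2}$, in place of the classical bound $q(S)-2$. For $k=1$, Theorem \ref{t:maps} says that a curve on a very general abelian variety of dimension $g\geq3$ has geometric genus at least $1+2^{(g-2)/2}$. Equivalently, no Jacobian of smaller dimension maps onto it.

\section*{Appendix}

The table lists the results of sections 6--8 for a generic pair of dimension $g\geq3$. The last column gives $\chi$ for an intersection of $c$ general translates of the theta divisor, computed from the Koszul complex. It is an upper bound for the least value of $\chi$ in that codimension.

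\medskip
\begin{center}\small
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{|c|l|l|l|}
\hline
$c$&$\chi(X)$ is at least&$m(X)$ is at most&theta intersections\\
\hline
$1$&$1$&$g\,\chi(X)$&$1$\\
\hline
$2$&$g-1$ and $2^{\sqrt g/2}$&$\chi(X)$&$2^g-2$\\
\hline
$3,\dots,g-1$&$\binom{g-1}{c-1}$, $2^{\sqrt g/2}$ and $2^{(c-1)/2}$&$3\cdot2^{-(c+1)/2}\chi(X)$&$\sum_j(-1)^j\binom cj(c-j)^g$\\
\hline
\end{tabular}
\end{center}

\end{document}
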